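\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[The second mixed projection problem]{A global uniqueness theorem for the second mixed projection problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There is an absolute constant $k_0$ such that, for $1\le i\le n-1-k_0$, balls are the only convex bodies $K\subset\mathbb{R}^n$ homothetic to $\Pi_i^2K$. This answers Problem 4.6 of \cite{Gardner} for all but a bounded number of orders in each dimension. For the same orders, the normalized iterates of $\Pi_i$ converge to a ball from every initial body.
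\end{abstract}

\maketitle

\section{Introduction}
We work in $\mathbb{R}^n$, with unit ball $B^n$ and unit sphere $S^{n-1}$. By a \emph{convex body} we mean a compact convex set that has interior points. If $K$ is a convex body, then $h_K$ is its support function and $S_i(K,\cdot)$ is its area measure of order $i$. For $1\le i\le n-1$, the projection body $\Pi_iK$ of order $i$ is determined by
\[h_{\Pi_iK}(u)=\frac12\int_{S^{n-1}}|u\cdot x|\,dS_i(K,x).\]

Gardner \cite[Problem 4.6]{Gardner} and Lutwak \cite[Problem 12.7]{Lut93} ask for all $K$ that are homothetic to $\Pi_i^2K$. For $i=1$ these are the balls, by a theorem of Schneider \cite{Sch77}. For $i=n-1$ the solutions include ellipsoids and the polytopes classified by Weil \cite{Weil}, and ellipsoids are locally the only ones \cite{Iv18,SZ}. For $1<i<n-1$, Ivaki \cite{Iv17} proved that a solution sufficiently $C^2$-close to a ball is a ball. Local results of this kind were extended to other Minkowski valuations in \cite{OS,O,BO}.

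The recent proofs of Petty's conjectured projection inequality \cite{CFLXX,OpenAI} concern the minimizers of a related functional, rather than all solutions of the equation. The projection centroid conjectures, which are the other subject of \cite{Iv17}, have been settled by Milman, Shabelman and Yehudayoff; see the account in \cite{DW}.

Here we remove both the regularity and the closeness assumption from Ivaki's theorem, except for a bounded number of orders.

\begin{theorem}\label{thm1}
There is an absolute constant $k_0$ for which the following holds. Let $1\le i\le n-1-k_0$, and let $K\subset\mathbb{R}^n$ be a convex body with $\Pi_i^2K=cK+v$, where $c>0$ and $v\in\mathbb{R}^n$. Then $K$ is a ball.
\end{theorem}

\begin{theorem}\label{thm2}
Let $1\le i\le n-1-k_0$, and let $K\subset\mathbb{R}^n$ be any convex body. The dilates of $\Pi_i^jK$ of mean width $2$ converge to $B^n$ in the Hausdorff metric as $j\to\infty$. In particular, if $\Pi_i^jK$ is homothetic to $K$ for some $j\ge1$, then $K$ is a ball.
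\end{theorem}

One expects Theorem \ref{thm1} to hold with $k_0=1$, and we do not prove this. Our constant is large and has not been computed, so the theorems say nothing in low dimensions. For the remaining orders $i\le n-2$ we show only that $S_i(K,\cdot)$ is absolutely continuous for every solution $K$ (Lemma \ref{ac}).

The proof is probabilistic. Put $k=n-1-i$. To a solution we attach two matrix fields, which for smooth bodies are normalized Newton tensors of $K$ and $\Pi_iK$, and a deficit $\delta\ge0$ that vanishes only for balls. Section \ref{sec:def} bounds $\delta$ by a multiple of the share of the traces carried by eigenvalues of order at least $n/\log n$. This already settles the case $k\ge C\log n$. Section \ref{sec:large} shows that this share is at most $C\delta/\sqrt k$.

\section{Preliminaries}
Throughout, $1\le i\le n-2$ and
\[d=n-1,\qquad m=i+1,\qquad k=n-m.\]
From now on $c,C$ are positive absolute constants that may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$. For a subspace $F$, we write $P_F$ for the orthogonal projection and $\sigma_F$ for the uniform probability measure on $S^{n-1}\cap F$, and $\sigma=\sigma_{\mathbb{R}^n}$. The volume of the parallelotope spanned by $v_1,\dots,v_j$ is $[v_1,\dots,v_j]$.

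For a symmetric matrix $A$ we put $A[v]=v\cdot Av$. Its operator, trace and Hilbert--Schmidt norms are $\|A\|,\|A\|_1,\|A\|_2$. Functions of $A$, such as $A_+$ and $\min(A,t)$, are defined spectrally. If $A$ acts on a subspace, they are computed there and then extended by zero. We will use the convex function
\[\psi(t)=\bigl(\sqrt{1+t}-\sqrt2\bigr)^2\asymp\frac{(t-1)^2}{1+t},\qquad t\ge0.\]

\subsection{Zonoids and volume sampling}
Let $\mu$ be an even probability measure on $S^{n-1}$ that is not concentrated on a proper subspace. Let $Z$ be the zonoid with $h_Z(x)=\frac12\int|x\cdot y|\,d\mu(y)$. By \cite[Section 5.3]{Schneider}, for compact convex sets $M_l$,
\begin{equation}\label{zon}
V(Z[j],M_1,\dots,M_{n-j})=\frac{(n-j)!}{n!}\int[y_1,\dots,y_j]\,V_F(P_FM_1,\dots,P_FM_{n-j})\,d\mu^{\otimes j},
\end{equation}
where $V_F$ is the mixed volume in $F=\{y_1,\dots,y_j\}^\perp$. Hence $S_i(Z,\cdot)$ is a multiple of the probability measure
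\begin{equation}\label{T}
\mathcal{T}\mu=\mathrm{const}\cdot\int[y_1,\dots,y_i]\,\sigma_{\{y_1,\dots,y_i\}^\perp}\,d\mu^{\otimes i}.
\end{equation}

Let $(Y_1,\dots,Y_m)$ have law proportional to $[y_1,\dots,y_m]\,\mu^{\otimes m}$. Put $G=\{Y_1,\dots,Y_m\}^\perp$, so that $\dim G=k$. Given the $Y_j$, let $\xi$ have law $\sigma_G$. We set
\[\Sigma=n\,\E\,\xi\otimes\xi=\frac nk\,\E P_G,\qquad |v|_\xi=\E|\xi\cdot v|.\]
The density $\varphi(y)$ of $Y_1$ with respect to $\mu$ is a multiple of $\int[y,y_2,\dots,y_m]\,d\mu^{\otimes i}$. This defines $\varphi(y)$, and conditioning on $Y_1=y$, for every unit vector $y$. The gradient on $S^{n-1}\cap G$ is $\nabla_G$.

\begin{lemma}\label{AF}
Let $k\ge3$.
\begin{enumerate}
\item For bounded $f$ and $1\le j<m$, the covariance of $f(Y_j)$ and $f(Y_{j+1})$ given $Y_1,\dots,Y_{j-1}$ is nonpositive.
\item For smooth $f$, $\Var f(\xi)\le\frac1{k-1}\E|\nabla_Gf(\xi)|^2$. The same holds given $Y_1$.
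\item For seminorms $f,g$,
\[\E f(\xi)g(\xi)\le\Bigl(2\,\E g(\xi)+Ck^{-1/2}\max_{S^{n-1}}g\Bigr)\E f(\xi).\]
\item $\E[P_Gu,P_Gv]\le C\,\E|P_Gu|\,\E|P_Gv|$ for all $u,v\in\mathbb{R}^n$.
\item $\varphi(y)\le2|y|_\xi/\int|\cdot|_\xi\,d\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $n-2$ reference sets suppressed, the inequalities of Aleksandrov--Fenchel and of Fenchel \cite[Sections 7.3, 7.4]{Schneider} read
\begin{align*}
V(M,M)V(M_0,M_0)&\le V(M,M_0)^2,\\
V(M,M')V(M_0,M_0)&\le2V(M,M_0)V(M',M_0).
\end{align*}
For (1), add a constant to make $f\ge0$. Apply the first inequality to the zonoid $M$ generated by $f\mu$ and to $M_0=Z$, with references $[0,Y_1],\dots,[0,Y_{j-1}]$, $Z[m-j-1]$, $B^n[k]$.

Next take the references $Z[m],B^n[k-2]$ and $M_0=B^n$. If $f=h_M$ and $g=h_{M'}$, then \eqref{zon} gives
\[\frac{V(M,M')}{V(B^n,B^n)}=\E\Bigl(fg-\frac{\nabla_Gf\cdot\nabla_Gg}{k-1}\Bigr)(\xi).\]
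A smooth function becomes a support function after adding a constant, so the first inequality gives (2). For the conditional version, replace one $Z$ by $[0,Y_1]$. The second inequality gives (3), since $|\nabla_Gf|\le\max_{S^{n-1}\cap G}f\le C\sqrt k\int f\,d\sigma_G$. Applied to two segments, it gives (4).

For (5), use the second inequality with $M=[0,y]$, $M'=B^n$, $M_0=Z$ and references $Z[m-1],B^n[k-1]$.
\end{proof}

\subsection{Matrix entropy}
The convexity argument below is due, in the scalar case, to Cryan, Guo and Mousa \cite{CGM}. For matrix-valued inequalities of this kind on matroids, see Ercan \cite{Ercan}. We prove the version that we need.

\begin{lemma}\label{ent}
Let $\rho$ be a measurable field of positive semidefinite $n\times n$ matrices of trace $n$ on $S^{n-1}$, with $\rho_0=\E\rho(\xi)$ invertible. There is a function $D\ge0$ with $\E D(Y_1)\le\frac1m\E\tr(\rho\log\rho)(\xi)$ such that
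\[\E[\tr B\rho(\xi)\mid Y_1=y]\ge\tr\rho_0(B-\tau B^2)-D(y)/\tau\]
for all symmetric $B$ and all $\tau>0$ with $\tau\|B\|\le1$.
\end{lemma}

\begin{proof}
We use Klein's inequality $\tr A(\log A-H)\ge\tr A-\tr e^H$ and Lieb's inequality \cite{Lieb}: for positive definite $A,A',S$,
\[\tr e^{\log A-\log S+\log A'}\le\int_0^\infty\tr A(S+tI)^{-1}A'(S+tI)^{-1}\,dt.\]
Put $\rho_j=\E[\rho(\xi)\mid Y_1,\dots,Y_j]$ and $\Phi_j=\E\tr\rho_j\log\rho_j$. We claim that $\Phi_0,\dots,\Phi_m$ is a convex sequence. By approximation, we may assume for this that $\rho$ is uniformly positive definite.

Let $\tilde\rho_j$ be $\rho_j$ with $Y_{j+1}$ in place of $Y_j$, and let $H=\log\rho_j-\log\rho_{j-1}+\log\tilde\rho_j$. Then
\[\Phi_{j+1}-2\Phi_j+\Phi_{j-1}=\E\tr\rho_{j+1}(\log\rho_{j+1}-H)\ge n-\E\tr e^H.\]
The right side of Lieb's inequality is a positive definite bilinear form in $(A,A')$, with value $\tr S$ at $(S,S)$. By Lemma \ref{AF}(1), $\E\tr e^H\le n$, which proves the claim.

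Let $D=\tr\rho_1(\log\rho_1-\log\rho_0)\ge0$. Then $\E D=\Phi_1-\Phi_0\le(\Phi_m-\Phi_0)/m$. Here $\Phi_0\ge0$ and $\Phi_m\le\E\tr(\rho\log\rho)(\xi)$ by Jensen's inequality. Finally, Klein's inequality with $H=\log\rho_0-\tau B$ and the Golden--Thompson inequality give
\[D+\tau\tr B\rho_1\ge\tr\rho_0(I-e^{-\tau B})\ge\tr\rho_0(\tau B-\tau^2B^2).\qedhere\]
\end{proof}

\subsection{A reverse Fenchel inequality}
Suppose that $\xi$ has a density, so that $|\cdot|_\xi$ is a norm of class $C^1$ away from the origin. For a unit vector $y$ put
\[\ell_y=\nabla\log|y|_\xi,\qquad v^y=v-(\ell_y\cdot v)y.\]
Since $\ell_y\cdot y=1$ and $|\ell_y\cdot v|\,|y|_\xi\le|v|_\xi$, we have $|v^y|_\xi\le2\min_s|v+sy|_\xi$.

\begin{lemma}\label{rev}
There is an absolute $c_0>0$ with the following property. If $\xi$ has a density, $k\ge3$ and $k^5\|\Sigma\|\le c_0n$, then for all $y\in S^{n-1}$ and $v\in\mathbb{R}^n$,
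\[|v^y|_\xi\le C\,\E\bigl[|\xi\cdot v|\bigm|Y_1=y\bigr],\qquad\varphi(y)\asymp\frac{|y|_\xi}{\int|\cdot|_\xi\,d\mu}.\]
\end{lemma}

\begin{proof}
We may assume that $y$ and $v$ are independent. We begin with a local form of Zhang's projection inequality; compare \cite{AB}. For a convex body $M$, let $\V$ be its volume, and let $\V(v_1,\dots,v_j)$ be $[v_1,\dots,v_j]$ times the volume of its projection along $v_1,\dots,v_j$. Then
\begin{equation}\label{zhang}
\V(y)\min_s\V(v+sy)\le8\,\V\cdot\V(y,v).
\end{equation}
Indeed, $g(z)=\operatorname{vol}(M\cap(M+z))$ is log-concave, and its derivative at $0$ in direction $z$ is $-\V(z)$. Hence $g(z)\le\V e^{-\V(z)/\V}$. The area of $\{(s,t):\V(sy+tv)\le1\}$ is at most $4$ divided by the left side of \eqref{zhang}. The integral of $g$ over a plane equals the integral of the squared areas of the sections of $M$ parallel to that plane. By the Cauchy--Schwarz inequality,
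\[\frac{\V^2}{\V(y,v)}\le\iint g(sy+tv)\,ds\,dt\le\frac{8\V^3}{\V(y)\min_s\V(v+sy)},\]
which is \eqref{zhang}.

Let $\Gamma$ be a list of $k-1$ independent standard Gaussian vectors. Applying \eqref{zhang} to the projection of $Z$ along $\Gamma$, we see that it holds for
\[\V_\Gamma(v_1,\dots,v_j)=\frac1{(m+1-j)!}\int[y_1,\dots,y_{m+1-j},v_1,\dots,v_j,\Gamma]\,d\mu^{\otimes(m+1-j)}.\]
Up to a common factor, the means of $\V_\Gamma$, $\V_\Gamma(z)$ and $\V_\Gamma(y,v)$ are
\[\frac1{m+1}\int|\cdot|_\xi\,d\mu,\qquad|z|_\xi,\qquad m\varphi(y)\,\E\bigl[|\xi\cdot v|\bigm|Y_1=y\bigr].\]

We show that $\V_\Gamma(z)$ is concentrated for $z\ne0$. It is a multiple of the average of $[P_U\Gamma]$ over $U=G\cap z^\perp$, where the law of $G$ is weighted by $|P_Gz|$. For fixed $U$, the variable $[P_U\Gamma]$ is a product of independent $\chi$ variables with $1,\dots,k-1$ degrees of freedom. Its variance is therefore at most $\prod_{j<k}(1+1/j)=k$ times its squared mean. By Gebelein's inequality \cite[Chapter 10]{Janson}, the correlation of $[P_U\Gamma]$ and $[P_{U'}\Gamma]$ is at most $\|P_UP_{U'}\|$. For a unit vector $u$, Lemma \ref{AF}(4) gives
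\[\E|P_Uu|=\frac{\E[P_Gz,P_Gu]}{\E|P_Gz|}\le C\sqrt{k\|\Sigma\|/n}.\]
Sum this over an orthonormal basis of an independent copy $U'$. It follows that the variance of $\V_\Gamma(z)$ is at most $C\sqrt{c_0}$ times its squared mean.

Now apply Chebyshev's inequality on a $\frac1{10}$-net of the unit circle of $|\cdot|_\xi$ in $\spn\{y,v\}$. If $c_0$ is small, then with probability at least $3/4$ the seminorm $\V_\Gamma(\cdot)$ is at least half its mean on this whole plane. Each of $\V_\Gamma$ and $\V_\Gamma(y,v)$ is at most four times its mean with probability at least $3/4$. So \eqref{zhang} yields
\[\frac{|y|_\xi}{\int|\cdot|_\xi\,d\mu}\,|v^y|_\xi\le C\varphi(y)\,\E\bigl[|\xi\cdot v|\bigm|Y_1=y\bigr].\]
Lemma \ref{AF}(5) gives the first assertion and the upper bound for $\varphi$. For the lower bound, average over a standard Gaussian $v$. The mean of $|v^y|_\xi$ is at least $\sqrt{2/\pi}\,(1-|\ell_y|\,|y|_\xi)$, and $|\ell_y|\,|y|_\xi\le\sqrt{\|\Sigma\|/n}\le1/2$.
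\end{proof}

\subsection{Random subsets}\label{sec:sub}
Let $2\le k\le d-1$ and $\lambda_1,\dots,\lambda_d>0$. Let $J$ and $J^-$ be random subsets of $\{1,\dots,d\}$ of sizes $k$ and $k-1$. Each has probabilities proportional to the product of the $\lambda_j$ over its complement. This is rejective sampling in the sense of H\'ajek \cite{Hajek}. Put
\begin{gather*}
p_j=\PP(j\in J),\qquad p_{jl}=\PP(j,l\in J),\qquad p_j^-=\PP(j\in J^-),\\
\kappa_j=\frac dk\,p_j,\qquad\kappa_j^-=\frac d{k-1}\,p_j^-,\qquad N=\diag(\kappa_j),\qquad N^-=\diag(\kappa_j^-).
\end{gather*}
Both matrices have trace $d$. For a unit vector $y\in\mathbb{R}^d$ let $a=N[y]$ and
\[Q[w]=\frac{d-1}{k-1}\,\frac{\sum_{j<l}p_{jl}(y_jw_l-y_lw_j)^2}{\sum_jp_jy_j^2},\qquad\Psi=\sum_j\Bigl(\frac{\kappa_jy_j^2}a+\frac1k\Bigr)\psi(\kappa_j).\]

\begin{lemma}\label{sub}
The following statements hold.
\begin{enumerate}
\item $\sum p_j^-(\kappa_j-1)\ge0$, $\tr\psi(N)\le2m$, and
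\[\tr\psi(N)\le2\sum(1-p_j^-)\psi(\kappa_j)+8\sum p_j^-(\kappa_j-1).\]
\item $Q\ge(1-\frac1d)N^--\frac2aNy\otimes Ny$.
\item $\|Q+\frac1aNy\otimes Ny-N\|_1+\frac md\|N-N^-\|_1\le C(\sqrt\Psi+\Psi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Newton's inequalities, the inclusion probabilities increase with the size of the subset. Put $p_{l|j}=p_{jl}/p_j$ for $l\neq j$. This also equals $\PP(l\in J^-\mid j\notin J^-)$. Conditioning on whether $j$ is chosen gives
\begin{equation}\label{inc}
p_l^-\le p_{l|j}\le p_l.
\end{equation}

(1) We have $p_l-p_j=(1-\lambda_l/\lambda_j)\PP(l\in J,j\notin J)$, and likewise for $J^-$. By \eqref{inc},
\[\PP(l\in J^-,j\notin J^-)\ge p_l^-(1-p_j)\ge p_l^-\,\PP(l\in J,j\notin J).\]
Hence $(p_l^--p_j^-)(\kappa_l-\kappa_j)\ge\frac kdp_l^-(\kappa_l-\kappa_j)^2$. Summing over $j$ and $l$ gives
\[\sum p_l^-(\kappa_l-1)\ge\frac k{2d}\sum p_l^-(\kappa_l-1)^2.\]
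If $p_l^-\ge1/2$, then $\psi(\kappa_l)\le(\kappa_l-1)^2/\kappa_l\le\frac{4k}dp_l^-(\kappa_l-1)^2$. This proves the first and third claims. Also $\tr\psi(N)\le\sum|\kappa_j-1|=2\sum(\kappa_j-1)_+\le2(d-k)$, because $\kappa_j\le d/k$.

(2) Put $t_j=1-p_j^-/p_j$, $P=\diag(p_j)$, $P^-=\diag(p_j^-)$ and $P_s=\diag(p_j1_{t_j>s})$. By \eqref{inc}, $p_{jl}\ge p_jp_l(1-\min(t_j,t_l))$. Lagrange's identity gives
\begin{align*}
\sum_{j<l}p_{jl}(y_jw_l-y_lw_j)^2&\ge P[y]P[w]-(Py\cdot w)^2-\int_0^1P_s[y]P_s[w]\,ds\\
&\ge P[y]P^-[w]-(Py\cdot w)^2,
\end{align*}
and (2) follows.

(3) Put $q_{jl}=\frac{d-1}{k-1}p_{l|j}\le2\kappa_l$, $r_j=\sum_{l\ne j}|q_{jl}-\kappa_l|$ and $\theta=\frac1d\sum\kappa_l|\kappa_l-1|$. For distinct $j,j',l$ we have $p_{l|j}=(1-p_{j'|j})u_l+p_{j'|j}v_l$. Here $u_l\ge v_l$ are the inclusion probabilities for sizes $k-1$ and $k-2$ with $j,j'$ deleted. Thus
\[\sum_{l\ne j,j'}|p_{l|j}-p_{l|j'}|=|p_{j'|j}-p_{j|j'}|\le|p_j-p_{j'}|.\]
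Since $\kappa_jq_{jl}$ is symmetric and $\sum_{l\ne j}q_{jl}=d-1$,
\[(d-1)(q_{jl}-\kappa_l)=\sum_{j'\ne l}\kappa_{j'}(q_{jl}-q_{j'l})+(\kappa_l-1)q_{jl}.\]
Therefore $r_j\le C(|\kappa_j-1|+\theta)$. By Lagrange's identity, the first norm in (3) is at most
\[\frac1a\sum_{j<l}\kappa_j|q_{jl}-\kappa_l|(y_j^2+y_l^2)=\sum_j\frac{\kappa_jy_j^2}a\,r_j.\]
Next, the identity $mp_l^-=\sum_{j\ne l}(1-p_j^-)p_{l|j}$ can be rewritten as
\[(m-1)(\kappa_l^--\kappa_l)=\sum_{j\ne l}(1-p_j^-)(q_{jl}-\kappa_l)+p_l^-(\kappa_l-1).\]
As $\sum|\kappa_j-1|\le2d\theta$, this gives $m\|N-N^-\|_1\le Cd\theta$. To conclude, use $|t-1|\le C(\sqrt{\psi(t)}+\psi(t))$ and $\kappa_l\le d/k$.
\end{proof}

\section{The area measures of a solution}\label{sec:sol}
Let $K$ be homothetic to $\Pi_i^2K$. Normalize $S_i(K,\cdot)$ and $S_i(\Pi_iK,\cdot)$ to probability measures $\nu$ and $\mu$. They are even, and
\[\nu=\mathcal{T}\mu,\qquad\mu=\mathcal{T}\nu.\]
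A prime will denote the object obtained by interchanging $\mu$ and $\nu$. Every statement below thus has a primed version.

Sample $Y_1,\dots,Y_m$ and $\xi$ from $\mu$ as above. Write $F=\{Y_1,\dots,Y_i\}^\perp=G\oplus\mathbb{R}\zeta$, where $\zeta=P_FY_m/|P_FY_m|$. Put
\begin{equation}\label{X}
X=t\zeta+\sqrt{1-t^2}\,\xi,
\end{equation}
where $t\in[-1,1]$ is independent of the rest and has density proportional to $|t|(1-t^2)^{(k-2)/2}$. Then $\E t^2=2/(k+2)$ and $\E t^4\le8/k^2$. Given the $Y_j$, the law of $X$ is proportional to $|x\cdot Y_m|\,\sigma_F$. By \eqref{T}, the law of $(X,Y_m)$ is
\begin{equation}\label{XY}
\mathcal{I}^{-1}|x\cdot y|\,d\nu(x)\,d\mu(y),\qquad\mathcal{I}=\iint|x\cdot y|\,d\nu\,d\mu.
\end{equation}
In particular, $(Y_m',X')$ has the same law as $(X,Y_m)$.

The vector $\zeta/(\zeta\cdot Y_m)$ is the last vector of the basis of $G^\perp$ dual to $Y_1,\dots,Y_m$. It is also the conditional mean of $X/(X\cdot Y_m)$, which is integrable by \eqref{XY}. By exchangeability,
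\begin{equation}\label{dual}
I=\frac kn\Sigma+m\,\E\frac{X\otimes Y_m}{X\cdot Y_m}.
\end{equation}
The last term of the primed identity is the transpose of the last term here. Hence
\begin{equation}\label{SS}
\Sigma=\Sigma'.
\end{equation}

\begin{lemma}\label{ac}
For every $1\le i\le n-2$, the measures $\mu$ and $\nu$ are absolutely continuous.
\end{lemma}

\begin{proof}
We first show that they vanish on proper subspaces. The argument is a double count in the spirit of the de Bruijn--Erd\H{o}s theorem.

Remove successively the lines of positive measure, the planes of positive remaining measure, and so on. This assigns to $\mu$-almost every $y$ a subspace $H(y)\ni y$, from a countable family, such that
\begin{equation}\label{H}
\mu\{y\in W:H(y)\not\subset W\}=0\quad\text{for every subspace }W.
\end{equation}
Define $H'(x)$ in the same way for $\nu$.

Let $L_l=\spn\{Y_j:j\ne l\}$ and $W=H'(X)^\perp$. The subspace $W$ takes countably many values, and $X$ has a conditional density on the sphere of $F=L_m^\perp$. So $W\subset L_m$ almost surely. At least $\dim W$ of the coordinates with respect to $Y_1,\dots,Y_i$ do not vanish on $W$. For each such index $j$,
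\[Y_j\in W+\spn\{Y_l:l\le i,\ l\ne j\}.\]
By \eqref{H} and Fubini's theorem, $H(Y_j)\subset L_m$ almost surely for these $j$. On the other hand, if $H(Y_m)\subset L_l$ for $q\ge1$ values of $l$, then $\dim H(Y_m)\le m-q$. By exchangeability,
\[\E\codim H'(X)\le\E\,\#\{l:H(Y_m)\subset L_l\}\le\E(\codim H(Y_m)-k)_+.\]
The primed inequality is $\E\codim H(Y_m)\le\E(\codim H'(X)-k)_+$. Since $k\ge1$, both codimensions vanish almost surely, as claimed.

Now $\mu=\mathcal{T}\nu$ is a mixture of measures $\sigma_E$ with $\dim E=k+1$. Choose $E_1,\dots,E_i$ independently from the mixing measure. Then choose unit vectors $y_j\in E_j$ and $x\perp y_1,\dots,y_i$ uniformly. It suffices to show that $x$ has a density.

By the first part, almost surely the $y_j$ are linearly independent and $E_j+\spn\{y_l:l\ne j\}$ has dimension $k+i>i$. Thus $P_{E_j}x\ne0$ for every $j$, almost surely. For fixed $E_1,\dots,E_i$, the tuple $(y_1,\dots,y_i,x)$ has a smooth density on the manifold of admissible tuples. The projection to $x$ is a submersion wherever all $P_{E_j}x\ne0$: a tangent vector $\dot x$ lifts by taking $\dot y_j=-(\dot x\cdot y_j)P_{E_j}x/|P_{E_j}x|^2$. Hence $\nu$ has a density, and by symmetry so does $\mu$.
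\end{proof}

From now on $k\ge3$. We denote the densities also by $\mu$ and $\nu$. Put $\mu_x=\mu\,\sigma_{x^\perp}$ and $A(x)=\int y\otimes y\,d\mu_x$. Let $\lambda_1,\dots,\lambda_d$ and $e_1,\dots,e_d$ be the eigenvalues and orthonormal eigenvectors of $A(x)$ on $x^\perp$. For $j\le d$ and $v_1,\dots,v_r\perp x$, the coarea formula and the Cauchy--Binet formula give
\begin{gather*}
\sigma_{\{y_1,\dots,y_j\}^\perp}(dx)\,\mu^{\otimes j}(dy)=c_{n,j}\,[y_1,\dots,y_j]\,\mu_x^{\otimes j}(dy)\,\sigma(dx),\\
\int[y_1,\dots,y_j,v_1,\dots,v_r]^2d\mu_x^{\otimes j}=j!\sum_{l_1<\dots<l_j}\lambda_{l_1}\cdots\lambda_{l_j}[e_{l_1},\dots,e_{l_j},v_1,\dots,v_r]^2.
\end{gather*}
So $\nu(x)$ and the density of $\xi$ are multiples of the elementary symmetric functions of $A(x)$ of degrees $i$ and $m$. For $\nu$-almost every $x$, the measure $\mu_x$ is finite, nonzero and absolutely continuous, so all $\lambda_j>0$. Section \ref{sec:sub} then defines $N(x)$, $N^-(x)$, $Q(x,y)$ and $\Psi(x,y)$ for unit vectors $y\perp x$. We put
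\[a=N(x)[y],\qquad b=N'(y)[x],\qquad\alpha=N(x)y-ay,\qquad\beta=N'(y)x-bx.\]

Given $X=x$, the law of $(Y_1,\dots,Y_i)$ is proportional to $[y_1,\dots,y_i]^2\mu_x^{\otimes i}$. Given $\xi=x$, the law of $(Y_1,\dots,Y_m)$ is proportional to $[y_1,\dots,y_m]^2\mu_x^{\otimes m}$. Since $|P_Gw|=[Y_1,\dots,Y_m,w]/[Y_1,\dots,Y_m]$, and similarly for $F$, we obtain
\begin{align}
\E[P_F\mid X=x]&=x\otimes x+\tfrac kdN(x),\label{PF}\\
\E[P_G\mid\xi=x]&=x\otimes x+\tfrac{k-1}dN^-(x),\label{PG}\\
\E[P_G\mid\xi=x,Y_1=y]&=x\otimes x+\tfrac{k-1}{d-1}Q(x,y),\label{PQ}\\
\E[Y_1\otimes Y_1/a\mid\xi=x]&=\tfrac1m\diag\bigl((1-p_j^-)/\kappa_j\bigr).\label{YY}
\end{align}
For \eqref{YY} we used that $\lambda_jp_j$ is proportional to $1-p_j^-$. Here and below, unless stated otherwise, functions of $(x,y)$ under $\E$ are evaluated at $(\xi,Y_1)$. Formula \eqref{PF} also gives the conditional mean of $P_F$ in the mixture \eqref{T} for $\nu$, because the law of $(F,X)$ differs from that mixture by a weight depending only on $x$.

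On pairs of orthogonal unit vectors consider the possibly infinite measure
\[\pi=\mathrm{const}\cdot\nu(x)\mu(y)\,\sigma_{x^\perp}(dy)\,\sigma(dx).\]
By the two formulas above, the law of $(\xi,Y_1)$ is a multiple of $a\pi$. Moreover, both $\mathcal{I}$ and the integral of $a\,\nu(x)\mu(y)$ are equal to
\[\int[y_1,\dots,y_m]\,d\mu^{\otimes m}\Big/\int[y_1,\dots,y_i]\,d\mu^{\otimes i},\]
up to factors depending only on $n$ and $i$. As $\mathcal{I}=\mathcal{I}'$, we can normalize $\pi$ so that
\begin{equation}\label{laws}
(\xi,Y_1)\text{ has law }a\pi,\qquad(Y_1',\xi')\text{ has law }b\pi.
\end{equation}
Recall that $Y_1'$ is distributed as $X$, and $Y_1$ as $X'$.

Finally, put $\rho(x)=N^-(x)+x\otimes x$. From \eqref{X} and \eqref{PF}--\eqref{PQ},
\begin{gather}
\E\rho(\xi)=\Sigma,\qquad\E[Q+\xi\otimes\xi\mid Y_1]=d\,\E[\xi\otimes\xi\mid Y_1],\label{schur}\\
\bar N:=\E N(X)=\frac d2\bigl(\E\,\xi\otimes\xi+\E X\otimes X\bigr)\le\Sigma+\frac dk\,\E\,\zeta\otimes\zeta.\label{Nbar}
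\end{gather}

\section{The deficit}\label{sec:def}
Let $\hat b(y)=\E[b\mid Y_1=y]$, and let $\hat a(x)$ be its primed version. Define
\[\delta=\E\bigl(1-\hat b(Y_1)\bigr)_++\E\bigl(1-\hat a(Y_1')\bigr)_+.\]

\begin{lemma}\label{coer}
We have $\int|Ny|^2d\pi\le1$, $\E b\le1$ and $\E|\alpha|^2/a\le\delta$. Moreover,
\begin{gather}
\E\psi(a)+\int\frac{(a-b)^2}{a+b}\,d\pi+\int(b-2a)_+\,d\pi\le C\delta,\label{hell}\\
\E\tr\psi(N(\xi))+\E\tr\psi(N(X))\le Cm\delta,\qquad\E\Psi\le Cn\delta/k.\label{psi}
\end{gather}
If $\delta=0$, then $K$ is a ball.
\end{lemma}

\begin{proof}
By \eqref{YY}, $\int|Ny|^2d\pi=1-g$, where $g=\frac1m\E\sum p_j^-(\kappa_j-1)$. Lemma \ref{sub}(1) shows that $g\ge0$. Since $|Ny|^2=a^2+|\alpha|^2$, adding the primed identity gives
\begin{equation}\label{sos}
\int\bigl((a-b)^2+|\alpha|^2+|\beta|^2\bigr)d\pi+g+g'=2-2\int ab\,d\pi\le\delta.
\end{equation}
This proves the first three claims.

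Fix $Y_1=y$ and $G$. Put $w=|P_G\beta|=\frac12|\nabla_Gb|$, and denote means over $\sigma_G$ by a bar. Then $w^2\le k\bar b\,b$ and $b+w\le2k\bar b$. As $b-\bar b$ is a spherical harmonic of degree two, its variance is $2\overline{w^2}/k$. So $\sigma_G(b<\bar b/2)\le8\overline{w^2}/(k\bar b^2)$. Treating this set and its complement separately, we find
\[\int\frac{w^2}{1+b}\,d\sigma_G\le\frac{10\,\overline{w^2}}{1+\bar b}\le20k\int\frac{|\beta|^2}{1+b+|\beta|}\,d\sigma_G.\]
By Lemma \ref{AF}(2) and \eqref{sos},
\[\E\Var(\sqrt{1+b}\mid Y_1)\le40\int\frac{a|\beta|^2\,d\pi}{1+b+|\beta|}\le40\int\bigl(|\beta|^2+|a-b||\beta|\bigr)d\pi\le C\delta.\]
For $f\ge0$ one has $\E(f-\sqrt{\E f^2})^2\le2\Var f$. Also $\E\psi(\hat b)\le\E|\hat b-1|\le2\delta$, because $\E\hat b\le1$. Hence $\int a\psi(b)\,d\pi\le C\delta$, and by symmetry $\int b\psi(a)\,d\pi\le C\delta$. The inequality $a\psi(a)\le2a\psi(b)+2(a-b)^2$ gives $\E\psi(a)\le C\delta$. The rest of \eqref{hell} follows from \eqref{sos} where $a+b\ge1/2$, and from $a+b\le C(a\psi(b)+b\psi(a))$ elsewhere.

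The function $\chi(t)=t\psi(t)$ satisfies $\chi''\le2$. The spectral measure of $N$ at $y$ has mean $a$ and variance $|\alpha|^2$, so $\chi(N)[y]\le\chi(a)+|\alpha|^2$. By \eqref{YY},
\[\frac1m\E\sum(1-p_j^-)\psi(\kappa_j)=\int\chi(N)[y]\,d\pi\le C\delta.\]
Together with $g\le\delta$ and Lemma \ref{sub}(1), this bounds $\E\tr\psi(N(\xi))$ and $\E\Psi$. To pass from $\xi$ to $X$, use $b\le2a+(b-2a)_+$ and $\tr\psi(N)\le2m$.

If $\delta=0$, then $N(x)=P_{x^\perp}$ for $\nu$-almost every $x$. For smooth $f$, the Laplacian of its restriction to a great subsphere has mean zero there. By \eqref{T} and \eqref{PF}, $\int\Delta f\,d\nu=\int\tr(N\nabla^2f)\,d\nu=0$. So $\nu=\sigma$, and $\Pi_iK$ and $K$ are balls.
\end{proof}

\begin{lemma}\label{mean}
Let $\Lambda$ be symmetric, with $\|\Lambda\|\le1$. Put $\delta_\Lambda=\delta+\frac1d\tr\Lambda^2$ and $M=\bar N+\E X\otimes X$. Then
\[\E|\Lambda\xi|^2\le C\delta_\Lambda,\qquad\E\bigl(\Lambda[X]-\E\Lambda[\xi]\bigr)^2\le\frac{C\delta_\Lambda}k,\qquad|\tr\Lambda(M-\Sigma)|\le\frac{Cd\,\delta_\Lambda}{\sqrt k}.\]
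\end{lemma}

\begin{proof}
By \eqref{Nbar} and \eqref{psi},
\[\E|\Lambda\xi|^2+\E|\Lambda X|^2=\frac2d\tr\Lambda^2\bar N\le\frac4d\tr\Lambda^2+\frac2d\,\E\tr(N(X)-2)_+\le C\delta_\Lambda.\]
Hence $\E|\Lambda\zeta|^2\le Ck\delta_\Lambda$ by \eqref{X}, and $\Var\Lambda[\xi]\le C\delta_\Lambda/k$ by Lemma \ref{AF}(2). The second claim follows from $|\Lambda[X]-\Lambda[\xi]|\le t^2|\Lambda\zeta|+3|t||\Lambda\xi|$. Finally, \eqref{laws} and \eqref{Nbar} give
\[\tr\Lambda(M-\Sigma)=\frac{d+2}2\int(b-a)\bigl(\Lambda[x]-\E\Lambda[\xi]\bigr)\,d\pi.\]
Apply the Cauchy--Schwarz inequality with weight $a+b$, and use \eqref{hell}.
\end{proof}

In view of \eqref{SS}, the primed version of this lemma compares $\Sigma$ with $M'=\E[N'(Y_1)+Y_1\otimes Y_1]$. In the rest of this section and in Section \ref{sec:large}, we assume that $\delta>0$ and that $k$, hence also $n$, exceeds a sufficiently large absolute constant.

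\begin{lemma}\label{mlarge}
We have $m\ge cn$ and $\tr\psi(\Sigma)\le\E\tr\psi(\rho(\xi))\le Cd\delta$.
\end{lemma}

\begin{proof}
For the first claim we may assume $m\le k$. Then $B=N'(y)-P_{y^\perp}$ has norm at most $1$ and trace zero, and $By=0$. By \eqref{schur}, $d(\hat b-1)=\E[\tr B(Q+\xi\otimes\xi)\mid Y_1]$. Lemmas \ref{sub}(3) and \ref{coer} give
\[d\,\E|\hat b-1|\le\E\Bigl(\|B\|_2\|N-P_{\xi^\perp}\|_2+\frac{|\alpha|^2}a+C\|B\|_2\sqrt\Psi+C\Psi\Bigr)\le Cm\delta.\]
Adding the primed inequality, we get $d\delta\le Cm\delta$, so $m\ge cn$.

Now $\psi(s)\le2\psi(t)+2\min(|s-t|,|s-t|^2)$, so Lemma \ref{sub}(3) gives $\tr\psi(\rho)\le2\tr\psi(N)+C\Psi$. Use \eqref{psi} and Jensen's inequality.
\end{proof}

For $T\ge2$, let $R(y)=N'(y)1_{\{N'(y)>T\}}$ be the part of $N'(y)$ with eigenvalues above $T$. Put
\[\eta=\frac1d\,\E\tr R(Y_1).\]

\begin{lemma}\label{master}
There is an absolute $\varepsilon>0$ such that $\delta\le C(\eta+\eta')$ for $T=\varepsilon^2d/\log n$.
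\end{lemma}

\begin{proof}
Let $0<\varepsilon<1$, and take $k$ so large that $k\ge\varepsilon^{-2}$ and $T\ge2$. The constants in this proof do not depend on $\varepsilon$. Put $\omega=\varepsilon\delta+\eta+\eta'$.

Let $B(y)=\min(N'(y),T)-P_{y^\perp}$, and split it into $B_0=\min(B,1)$ and $B_1=B-B_0\ge0$. Since $By=0$, Lemma \ref{sub} gives
\begin{align*}
\tr B_0(Q-N^-)&\ge-\frac{|\alpha|^2}a-C\|B_0\|_2\sqrt\Psi-C\Psi,\\
\tr B_1(Q-N^-)&\ge-\frac{2d}k\,\frac{|\alpha|^2}a-\frac{\tr B_1}{k-1}.
\end{align*}
Also $\|B_0\|_2^2+\tr B_1\le C\tr\psi(N')$. By \eqref{schur} and Lemma \ref{coer},
\[d(\hat b(y)-1)\ge\E[\tr B\rho(\xi)\mid Y_1=y]-e_1(y),\]
where $e_1\ge0$ and $\E e_1\le Cd\delta/\sqrt k$.

Apply Lemma \ref{ent} with $\tau=\varepsilon/T$. For $0\le t\le n$ we have $t\log t-t+1\le C\psi(t)\log n$. So Lemma \ref{mlarge} gives $\E D\le C\delta\log n$, that is, $\E D/\tau\le C\varepsilon d\delta$. Put $\Lambda=\min(\Sigma,3)-I$. Then
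\[-\tr\Lambda=\tr(\Sigma-3)_+\le Cd\delta,\qquad\tr\Lambda^2\le Cd\delta.\]
We have $B-\tau B^2\ge-(1+\varepsilon)I$ and $\tau B^2\le C\varepsilon\psi(N')$. As $N'-P_{y^\perp}$ has trace zero,
\begin{align*}
\tr\Sigma(B-\tau B^2)&\ge\tr(I+\Lambda)(B-\tau B^2)+(1+\varepsilon)\tr\Lambda\\
&\ge\tr\Lambda(N'+y\otimes y)-3\tr R-C\varepsilon\tr\psi(N')-C\varepsilon d\delta.
\end{align*}
Altogether, for some $e\ge0$ with $\E e\le Cd\omega$,
\begin{equation}\label{key}
d(\hat b(y)-1)\ge\tr\Lambda\bigl(N'(y)+y\otimes y\bigr)-e(y).
\end{equation}

Take expectations, and use $\E\hat b\le1$ and the primed Lemma \ref{mean}. This gives
\[\tr\Lambda^2+|\tr\Lambda|=\tr\Lambda\Sigma\le Cd\omega.\]
The same lemma, applied to $\Lambda^2/4$, now gives $\E\tr\Lambda^2(I+N')\le Cd\omega$. By \eqref{key} and the Cauchy--Schwarz inequality in an eigenbasis of $N'$,
\[d(1-\hat b)_+\le e+|\tr\Lambda|+C\sqrt{\tr\psi(N')\,\tr\Lambda^2(I+N')}.\]
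Taking expectations and adding the primed inequality, we obtain $\delta\le C(\omega+\sqrt{\omega\delta})$. Hence $\delta\le C\omega$, and it remains to choose $\varepsilon$ small.
\end{proof}

\section{The large eigenvalues}\label{sec:large}
Fix $T$ as in Lemma \ref{master}. Since $\delta>0$ and $N,N'\le\frac dkI$, we must have $T<d/k$. Thus
\[k\le C\log n,\qquad\operatorname{rank}R(y)\le d/T\le C\log n.\]

\begin{lemma}\label{norms}
We have $\|\Sigma\|^2\le Cn\log n$, so Lemma \ref{rev} applies to both $\mu$ and $\nu$. Moreover,
\[\int|x\cdot v|\,d\nu(x)\asymp|v|_\xi,\qquad\int|y\cdot v|\,d\mu(y)\asymp|v|_{\xi'},\qquad\mathcal{I}\asymp\E|\xi'|_\xi.\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{ent} to the field $n\,x\otimes x$, with $B=N'(y)$ and $\tau=1/(2n)$. Since $\E b\le1$ and $m\ge cn$, we get $\tr\Sigma\bar N'\le Cn\log n$. By \eqref{SS} and \eqref{Nbar}, $\bar N'\ge\Sigma/4$. This proves the first claim.

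By \eqref{XY}, $\varphi(y)=\mathcal{I}^{-1}\int|x\cdot y|\,d\nu(x)$. So Lemma \ref{rev} shows that $\int|x\cdot y|\,d\nu(x)$ is comparable to a fixed multiple of $|y|_\xi$. These two functions of $y$ have the same mean over the sphere, so the multiple can be taken to be $1$. The second equivalence is the primed one. The third follows from the first two by Fubini's theorem.
\end{proof}

\begin{lemma}\label{small}
$\delta\le Ck^{-1/4}$.
\end{lemma}

\begin{proof}
Fix $y$. Let $P$ be the projection onto the range of $R=R(y)$. Choose a unit vector $u$ with $R\ell_y\in\mathbb{R}u$, and put $f_y(x)=|P_{u^\perp}Rx|$. Then $f_y(x)\le|Rx-(x\cdot y)R\ell_y|$. Apply Lemma \ref{rev} to $v=R\gamma$ and average over a standard Gaussian $\gamma$. This gives
\[\phi(y):=\E f_y(\xi)\le C\,\E\bigl[|R\xi|\bigm|Y_1=y\bigr].\]
Consequently $\E\phi(Y_1)\le C\int a|N'x|\,d\pi\le C$, by Lemma \ref{coer} and the Cauchy--Schwarz inequality.

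Let $\theta=k^{-1/4}$, $\Theta=(\Sigma+\theta I)^{-1}$ and $g(x)=|P\Theta x|$. Then $g\le1/\theta$ on the sphere, and $\E g(\xi)^2\le C\log n/(n\theta)\le\theta^2$. Lemma \ref{AF}(3), with $y$ still fixed, gives
\[Cn\theta\,\phi(y)\ge n\,\E f_y(\xi)g(\xi)\ge\tr P_{u^\perp}R\Sigma\Theta P\ge\tr R-\theta\tr N'\Theta-\frac dk.\]
In the last step we used $\Sigma\Theta=I-\theta\Theta$, $\|\Sigma\Theta\|\le1$ and $\|R\|\le d/k$. By \eqref{Nbar}, $\theta\tr\bar N'\Theta\le\theta n+d/k$. Averaging over $y=Y_1$ gives $\eta\le C\theta$. The same holds for $\eta'$, and Lemma \ref{master} applies.
\end{proof}

The next lemma improves this estimate of $\eta$ to one that is linear in $\delta$. The idea is that a large eigenvalue of $N'$ produces a vector $w$ with $|w|_\xi$ very small. By \eqref{dual}, such a $w$ is nearly orthogonal to the analogous vectors produced by $N$.

\begin{lemma}\label{linear}
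$\eta\le C\delta/\sqrt k$.
\end{lemma}

\begin{proof}
For a subspace $E$ of dimension $q\ge3$, the density of $x\cdot w$ under $\sigma_E$ is at most $C\sqrt q/|P_Ew|$. Hence
\begin{equation}\label{ball}
|P_Ew|^2\,\sigma_E\{|x\cdot w|\le\tau\}\le Cq\tau\int|x\cdot w|\,d\sigma_E.
\end{equation}

\emph{Step 1: bounds for the norms.} Put $U=\E(I-\rho(\xi))_+$. Then $0\le U\le I$, and $\tr U^2\le Cd\delta$ by Lemma \ref{mlarge}. Split according to whether $|\xi\cdot w|\le|w|/\sqrt n$. Using \eqref{PG} and \eqref{ball} on this event, and Markov's inequality on its complement, we get
\begin{equation}\label{thin}
|w|^2-U[w]=\E\min(\rho(\xi),1)[w]\le C\sqrt n\,|w|\,|w|_\xi.
\end{equation}
By Lemma \ref{small} and the primed Lemma \ref{mean},
\[\E U[\xi']\le C\sqrt\delta\le1/8,\qquad\PP(U[Y_1]>1/4)\le C\delta/k.\]
Taking $w=\xi'$ in \eqref{thin}, we see from Lemma \ref{norms} that $\mathcal{I}\ge c/\sqrt n$. Since $|x|_{\xi'}\le\sqrt{\|\Sigma\|/n}$ on the sphere, \eqref{XY} shows that
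\begin{equation}\label{dens}
\text{the law of $X$ is at most }C\|\Sigma\|^{1/2}\,\nu.
\end{equation}
Also, \eqref{dual} gives
\begin{equation}\label{pair}
|w\cdot v|\le k\,|w|_\xi|v|+Cn^{3/2}|w|_\xi|v|_{\xi'}\qquad\text{for all }w,v\in\mathbb{R}^n.
\end{equation}

\emph{Step 2: typical points.} Call $y$ \emph{typical} if
\[U[y]\le1/4,\qquad\E[a\mid Y_1=y]\le k,\qquad\E[b/a\mid Y_1=y]\le k.\]
By Step 1 and \eqref{hell}, $Y_1$ fails to be typical with probability at most $C\delta/k$.

Let $y$ be typical, and let $v\perp y$ satisfy $N'(y)^{-1}[v]\le1$, so that $|v|\le\sqrt{d/k}$. By \eqref{laws} and the primed \eqref{YY},
\[\E[(\xi\cdot v)^2/a\mid Y_1=y]\le\frac1m\E[b/a\mid Y_1=y]\le\frac km.\]
Lemma \ref{rev} and the Cauchy--Schwarz inequality give the first of the bounds
\begin{equation}\label{typ}
|v^y|_\xi\le Ck/\sqrt n,\qquad|\ell_y\cdot v|\le3\sqrt{d/k}.
\end{equation}
Suppose that the second bound fails. Then $|v^y|\ge|\ell_y\cdot v|>3\sqrt{d/k}$, and
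\[\sqrt{U[v^y]}\le|v|+\tfrac12|\ell_y\cdot v|\le\tfrac56|v^y|.\]
By \eqref{thin}, $|v^y|\le Ck$. This is impossible for large $n$, as $k\le C\log n$.

Write $N'(y)=\sum v_j\otimes v_j$ with orthogonal $v_j$, and put $\tilde N'(y)=\sum v_j^y\otimes v_j^y$. The second bound in \eqref{typ} says that $N'[\ell_y]\le9d/k$. Hence
\begin{equation}\label{tilde}
\tilde N'\le2N'+\frac{18d}k\,y\otimes y,\qquad N'\le2\tilde N'+\frac{18d}k\,y\otimes y.
\end{equation}
Typical points $x$ and the matrices $\tilde N(x)$ are defined symmetrically. Put
\[W=\E\Bigl[1_{\{Y_1\text{ typical}\}}\sum_{|v_j|^2>T}v_j^{Y_1}\otimes v_j^{Y_1}\Bigr],\qquad S=\E\bigl[1_{\{X\text{ typical}\}}\tilde N(X)\bigr].\]
Since $|v_j^y|\ge|v_j|$, we get from \eqref{tilde} and \eqref{Nbar} that
\begin{equation}\label{W}
d\eta\le\tr W+Cd\delta/k,\qquad W\le CM'.
\end{equation}
Similarly $\bar N\le2S+\frac{36}k\bar N+S_1$, where $S_1\ge0$ is the contribution of the atypical $x$. Thus
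\begin{equation}\label{S}
\Sigma\le4\bar N\le C(S+S_1),\qquad\tr S_1\le Cd\delta/k.
\end{equation}

\emph{Step 3: $W$ and $S$ are nearly orthogonal.} Let $w=v_j^y/|v_j^y|$ come from a term of $W$. By \eqref{typ},
\[|w|_\xi\le\frac{Ck}{\sqrt{nT}}\le\frac{C\log^{3/2}n}n.\]
For typical $x$, the primed \eqref{typ} and \eqref{pair} give
\[\tilde N(x)[w]=\sup\{(w\cdot v^x)^2:v\perp x,\ N(x)^{-1}[v]\le1\}\le C(kn|w|_\xi)^2\le C\log^5n.\]
We use this bound where $|x\cdot w|>n^{-1/2}$. By Lemma \ref{norms}, this set has $\nu$-measure at most $C\sqrt n\,|w|_\xi$. On its complement we use
\[\tilde N(x)[w]\le\frac{18d}k\,\E\bigl[|P_Fw|^2\bigm|X=x\bigr],\]
which follows from \eqref{tilde} and \eqref{PF}. By \eqref{ball}, the $\nu$-integral of the right side over $\{|x\cdot w|\le n^{-1/2}\}$ is also at most $C\sqrt n\,|w|_\xi$. Hence, by \eqref{dens} and Lemma \ref{norms},
\[S[w]\le C\|\Sigma\|^{1/2}\sqrt n\,|w|_\xi\log^5n\le n^{-1/5}.\]
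Therefore $\tr WS\le n^{-1/5}\tr W$.

\emph{Step 4: conclusion.} Let $P$ be the spectral projection of $S$ for the interval $[0,2n^{-1/5}]$. Step 3 gives $\tr W\le2\tr PW$. By \eqref{S} and Lemma \ref{mlarge},
\[\tr P\Sigma\le Cn^{-1/5}\tr P+Cd\delta/k,\qquad\tr P\le2\tr P\Sigma+\tr(I-2\Sigma)_+\le2\tr P\Sigma+Cd\delta.\]
So $\tr P\le Cd\delta$ and $\tr P\Sigma\le Cd\delta/k$. The primed Lemma \ref{mean} now gives $\tr PM'\le Cd\delta/\sqrt k$, and \eqref{W} completes the proof.
\end{proof}

\section{The mixed projection problem}
\begin{proof}[Proof of Theorem \ref{thm1}]
Let $k=n-1-i$ be large, and suppose that $\delta>0$. Lemma \ref{master}, Lemma \ref{linear} and its primed version give $\delta\le C\delta/\sqrt k$. This is false once $k$ exceeds an absolute constant. So $\delta=0$, and $K$ is a ball by Lemma \ref{coer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $V_m$ be the $m$th intrinsic volume, and put
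\[\mathcal{P}(K)=V_m(\Pi_iK)/V_m(K)^i.\]
This functional is continuous and invariant under homotheties. By Lutwak's class reduction \cite{Lut90} (see also \cite[Proposition 1]{O}), $\mathcal{P}(\Pi_iK)\le\mathcal{P}(K)$, with equality only if $\Pi_i^2K$ is homothetic to $K$.

We check that the iterates do not degenerate. In this paragraph, all comparisons hold up to factors depending on $n$. Let $a_1\ge\dots\ge a_n$ be the semiaxes of the John ellipsoid of $K$. Then $V_m(K)$ is comparable to $a_1\cdots a_m$. Since $h_{\Pi_iK}(u)$ is a multiple of $V_i(P_{u^\perp}K)$, the body $\Pi_iK$ is comparable to a box with sides $a_1\cdots a_m/\max(a_j,a_m)$, $1\le j\le n$. So the ratio of its circumradius to its inradius is comparable to $a_1/a_m$. Moreover, $\mathcal{P}(K)$ is comparable to
\[\frac{a_1\cdots a_m}{\prod_{j>k}\max(a_j,a_m)}\ge\frac{a_1}{a_m}.\]

As $\mathcal{P}(\Pi_i^jK)$ does not increase with $j$, the normalized iterates lie in a compact family of origin-symmetric convex bodies. Every limit point $L$ satisfies $\mathcal{P}(\Pi_iL)=\mathcal{P}(L)$, so $L=B^n$ by Theorem \ref{thm1}.
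\end{proof}

\end{document}
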